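\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\bE{\mathbb E}
\def\bP{\mathbb P}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\fq{\mathfrak q}
\def\ff{\mathfrak f}
\def\sW{\mathsf W}
\def\eps{\varepsilon}
\def\tr{{\rm Tr}\,}
\def\dist{{\rm dist}}

\begin{document}

\title{Subelliptic estimates and semiclassical Weyl laws\\ for non-differentiable vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

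\begin{abstract}
We prove subelliptic estimates and semiclassical Weyl laws for sub-Laplacians built from vector fields that are only H\"older continuous, so that no Lie bracket is defined. H\"ormander's condition is replaced by a roughness condition, which yields the optimal gain. Almost every H\"older distribution of rank at least two is subelliptic. For fractional Brownian perturbations of any stratified group, we obtain an almost sure Weyl law with a fractional homogeneous dimension. For step-two fields of class $C^1$, the same theorem gives the usual Plancherel integral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of H\"ormander \cite{Ho} and of Rothschild and Stein \cite{RS}, the analysis of sums of squares has rested on Lie brackets. They determine the gain of derivatives and produce the nilpotent groups that serve as local models. These groups govern the eigenvalue asymptotics, as M\'etivier showed \cite{Me}; see \cite{CHT} for singular structures. Fischer and Mikkelsen \cite{FM} developed a semiclassical functional calculus on graded groups and nilmanifolds. They deduced a Weyl law for $\eps^2\cL_A+V$, with $\cL_A$ a sub-Laplacian in divergence form, whose coefficient is a Plancherel integral. They present this as a step towards subelliptic operators in less flat geometries. Related asymptotics for Rockland operators appear in \cite{LMSZ}.

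In all these works the vector fields are smooth. For elliptic operators, Weyl laws are known under weak regularity assumptions, see e.g.\ \cite{Fr,Mi}, and the exponent does not depend on the regularity. The subelliptic case is different, since the local model is itself obtained by differentiating the fields. The theory of non-smooth H\"ormander fields \cite{MM,BBP} keeps enough derivatives to define brackets. Without brackets, estimates are known for diagonal systems \cite{FL} and shear flows \cite{We,CCW,GG}. Distributions that are only H\"older continuous are common in hyperbolic dynamics. For them, Simi\'c \cite{Si} and T\"ureli \cite{Tu} obtained estimates for the control distance in corank one.

This paper treats H\"older distributions of arbitrary rank $d\geq2$ and corank $m\geq 1$, with no symmetry and with any H\"older exponent.

\subsection*{Novelty and importance}
Our first result (Theorem \ref{thm_sub}) is a H\"ormander theorem without brackets. If the fields are $\gamma$-H\"older and their non-integrability at scale $r$ is at least of order $r^\gamma$, then the subelliptic estimate holds with the optimal gain $1/(1+\gamma)$. For $\gamma<1$, this exceeds the gain of every smooth non-elliptic system. Even the existence of the operator is part of the conclusion: the divergence of the fields need not be a function, and we deduce the closability of the quadratic form from the estimate. A prevalent $\gamma$-H\"older distribution is subelliptic with every gain below $1/(1+\gamma)$ (Corollary \ref{cor_prev}).

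Our second result (Theorem \ref{thm_weyl}) is a Weyl law in which the tangent group is replaced by the \emph{law} of the blow-ups of the distribution. As in \cite{FM}, the coefficient is the integral of a trace of an operator-valued symbol. The symbol is now a magnetic Laplacian with a self-similar, possibly random, vector potential. When the blow-ups are linear, we recover the Plancherel integral. This gives the Weyl law in step two for fields of class $C^1$, and for suitable Lipschitz fields (Corollary \ref{cor_lip}).

We know of no earlier Weyl law for sub-Laplacians of non-differentiable distributions. Morin and Mouzard \cite{MoM} studied a single magnetic Laplacian with a white noise field, for which the exponent remains the elliptic one. Our roughness condition is in the spirit of the conditions in \cite{HP,We,CCW,GG} and of the scale-dependent non-integrability in \cite{Ts}. The use of coherent states and Riesz means goes back to Berezin and Lieb; see \cite{Fr}.

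We obtain leading terms only. Smooth structures of step three or more do not satisfy our hypotheses, so our results complement those of \cite{Me,FM} and do not contain them.

\subsection*{An application}
Consider a stratified group of any step, with first stratum of dimension $d$. In exponential coordinates $(x,t)\in\bR^d\times\bR^m$, its horizontal fields are the components of $\nabla_x+a_0\nabla_t$ for a polynomial $d\times m$ matrix $a_0$. An arbitrarily small H\"older noise changes its spectral asymptotics completely.

\begin{theorem}\label{thm_intro}
Let $d\geq2$, $m\geq1$, $n=d+m$, and let $a_0:\bR^n\to\bR^{d\times m}$ be locally Lipschitz. Let $\sW$ be a $d\times m$ matrix of independent L\'evy fractional Brownian fields on $\bR^n$ of index $H\in(0,1)$. For $\sigma\neq0$, set
$$
a=a_0+\sigma\sW,\qquad Z=\nabla_x+a\nabla_t,\qquad Q=d+m(1+H).
$$
Almost surely, the following holds for every non-empty bounded open set $\Omega$ with $|\partial\Omega|=0$, every continuous positive definite $d\times d$ matrix $A$, and every continuous real function $V$ on $\bR^n$.
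\begin{enumerate}
\item The estimate $\|u\|_{H^\vartheta}\leq C(\|Zu\|_{L^2}+\|u\|_{L^2})$, $u\in C_c^\infty(\Omega)$, holds for $\vartheta<1/(1+H)$ and fails for $\vartheta>1/(1+H)$.
\item The form $\int\langle AZu,Zu\rangle$ is closable on $C_c^\infty(\Omega)$. The associated operator $\cL_A$ has compact resolvent, and for every $E\in\bR$,
$$
\lim_{\eps\to0}\eps^{Q}\,\tr 1_{(-\infty,E]}(\eps^2\cL_A+V)
=|\sigma|^{-m}\int_\Omega \mathbf c\big(a(p),A(p)\big)\,(E-V(p))_+^{Q/2}\,dp<\infty .
$$
Here $\mathbf c$ is a positive deterministic function, depending only on $d$, $m$ and $H$.
\end{enumerate}
\end{theorem}

In particular, the number of eigenvalues of $\cL_A$ below $\lambda$ is equivalent to a positive multiple of $\lambda^{Q/2}$. Every real number between $d+m$ and $d+2m$ thus occurs as a homogeneous dimension.

\subsection*{Organisation of the paper}
Section \ref{sec_prel} introduces the roughness condition. The subelliptic estimate is proved in Section \ref{sec_sub} and the Weyl law in Section \ref{sec_weyl}; both sections are deterministic. Section \ref{sec_fbm} verifies their hypotheses for fractional Brownian fields. The appendix contains the proof of a commutator estimate.

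\section{Preliminaries on H\"older vector fields}\label{sec_prel}

\subsection{Notation}
Throughout, $d\geq2$, $m\geq1$ and $n=d+m$. To a continuous map $a:\bR^n\to\bR^{d\times m}$ we associate
$$
Z=\nabla_x+a\nabla_t,\qquad\mbox{that is,}\quad Z_j=\partial_{x_j}+\sum_k a_{jk}\partial_{t_k}.
$$
Locally, every continuous distribution of rank $d$ is spanned by such fields. We write $J_r=(-r/2,r/2)^d$ and $I_r=(-r/2,r/2)^m$, and $B_R$ for the ball of radius $R$ centred at $0\in\bR^n$. For $\theta\in\bR^{d\times m}$, let
$$
S_\theta(y,t)=(y,t+\theta^Ty).
$$
In the coordinates $(y,t)\mapsto p+S_\theta(y,t)$, we have $Z=\nabla_y+(a-\theta)\nabla_t$.

We denote the $L^2$-norm by $\|\cdot\|$, the H\"older seminorm by $[\,\cdot\,]_\gamma$, and set $\|a\|_{C^{0,\gamma}}=\sup|a|+[a]_\gamma$. For $0<\vartheta<1$, the norm of the Besov space $B^\vartheta_{2,\infty}$ is
$$
\|u\|_\vartheta=\|u\|+\sup_{z\neq0}|z|^{-\vartheta}\|u(\cdot+z)-u\|.
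$$
Fix $\rho\in C_c^\infty(B_{1/2})$ with $\rho\geq0$ and $\int\rho=1$. Set $\rho_\delta=\delta^{-n}\rho(\cdot/\delta)$ and $u_\delta=\rho_\delta*u$. For $0<\vartheta'<\vartheta$ and $0<\delta\leq1$, the Plancherel formula gives the standard inequalities
\begin{gather}
\|u\|_\vartheta\leq C\Big(\|u\|+\sup_{0<\delta\leq1}\delta^{1-\vartheta}\|\nabla u_\delta\|\Big),\qquad
\|u\|_{H^{\vartheta'}}\leq C\|u\|^{1-\vartheta'/\vartheta}\|u\|_\vartheta^{\vartheta'/\vartheta},\label{eq_besov1}\\
\|u-u_\delta\|+\delta^2\|\nabla^2u_\delta\|\leq C\delta^\vartheta\|u\|_\vartheta.\label{eq_besov2}
\end{gather}

We also need a variant of Friedrichs' lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem_comm}
Let $0<\gamma\leq1$, $\vartheta'>1-\gamma$ and $\varphi\in C_c^\infty(\bR^N)$. For $b\in C^{0,\gamma}(\bR^N)$, $u\in C_c^\infty(\bR^N)$ and $0<\delta\leq1$, we have
$$
\|b\,(\varphi_\delta*\partial_iu)-\varphi_\delta*(b\,\partial_iu)\|\leq C[b]_\gamma\|u\|_{H^{\vartheta'}},
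$$
where $\varphi_\delta=\delta^{-N}\varphi(\cdot/\delta)$ and $C$ is independent of $b$, $u$ and $\delta$.
\end{lemma}

\subsection{Roughness}
We measure non-integrability by restricting $a$ to a slice $p+S_\theta(J_r\times\{0\})$ and computing its distance to the gradients:
\begin{equation}\label{eq_Theta}
\Theta_a(p,\theta,r)=\min_{\eta\in\bR^m,\,|\eta|=1}\ \inf_{f\in H^1(J_r)}
\Big(r^{-d}\int_{J_r}\big|a\big(p+S_\theta(y,0)\big)\eta-\nabla f(y)\big|^2dy\Big)^{1/2}.
\end{equation}
This quantity is unchanged when a constant matrix is added to $a$. The relevant slices are parallel to the distribution at a nearby point, so we set
$$
\Theta^*_a(p,r)=\inf_{t\in I_r}\Theta_a\big(p+(0,t),a(p),r\big).
$$

\begin{definition}
The map $a$ is \emph{$\beta$-rough near} a set $U$, with constant $\Lambda\geq1$, when
$$
\Theta_a^*(p,r)\geq r^\beta/\Lambda\qquad\mbox{for all }\ 0<r\leq1/\Lambda\ \mbox{ and }\ \dist(p,U)\leq1/\Lambda .
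$$
\end{definition}

\begin{ex}\label{ex_C1}
Let $a$ be of class $C^1$. On the slices defining $\Theta^*_a(p,r)$, the field $a\eta$ is a constant plus $\sum_iy_i(Z_ia)(p)\eta$, up to a locally uniform $o(r)$. This linear field is a gradient exactly when $\eta$ annihilates all the brackets $[Z_i,Z_j](p)\in\bR^m$. Hence $a$ is $1$-rough near a compact set if and only if H\"ormander's condition holds there with step two.
\end{ex}

\section{Subelliptic estimates}\label{sec_sub}

\subsection{The main result}
We call a pair $(\gamma,\beta)$ \emph{admissible} when $0<\gamma\leq\beta\leq1$ and
\begin{equation}\label{eq_vartheta}
\vartheta:=1-\frac{\beta}{1+2\gamma-\beta}>1-\gamma .
\end{equation}
If $\beta=\gamma$, then $\vartheta=1/(1+\gamma)$ and the pair is admissible. Nearby pairs with $\gamma\leq\beta\leq 1$ are therefore admissible too.

\begin{theorem}\label{thm_sub}
Let $(\gamma,\beta)$ be admissible and let $U\subset\bR^n$ be open. Assume that $\|a\|_{C^{0,\gamma}(\bR^n)}\leq\Lambda$ and that $a$ is $\beta$-rough near $U$ with constant $\Lambda$. Then
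$$
\forall u\in C_c^\infty(U)\qquad\|u\|_\vartheta\leq C\Lambda^k\big(\|Zu\|+\|u\|\big),
$$
where $C$ and $k$ depend only on $n$, $\gamma$ and $\beta$.
\end{theorem}

\begin{remark}\label{rem_opt}
No $a\in C^{0,\gamma}$ has a gain larger than $1/(1+\gamma)$. Indeed, in the coordinates $p+S_{a(p)}(y,t)$, take $u=\rho(y/r,t/r)\exp(ir^{-1-\gamma}t_1)$. Then $\|Zu\|\leq Cr^{-1}\|u\|$, while the frequency of $u$ is of order $r^{-1-\gamma}$.
\end{remark}

\begin{corollary}\label{cor_close}
In addition to the assumptions of Theorem \ref{thm_sub}, let $U$ be bounded and let $A$ be continuous and positive definite on $\overline U$. Then
$$
\fq(u)=\int\langle AZu,Zu\rangle
$$
is closable on $C_c^\infty(U)$, and the operator $\cL_A$ associated with its closure has compact resolvent.
\end{corollary}

\begin{proof}
Suppose that $u_j\to0$ and $Zu_j\to F$ in $L^2$. By Theorem \ref{thm_sub} and \eqref{eq_besov1}, $u_j\to0$ in $H^{\vartheta'}$ for some $\vartheta'>1-\gamma$. For fixed $\delta$, we have $Z(\rho_\delta*u_j)\to0$, so Lemma \ref{lem_comm} gives $\rho_\delta*F=0$. Hence $F=0$. The form domain embeds compactly into $L^2(U)$ by Rellich's theorem.
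\end{proof}

\subsection{Proof of Theorem \ref{thm_sub}}
In this section, $\lesssim$ denotes an inequality up to a factor $C\Lambda^k$. The following lemma replaces the usual bracket computation.

\begin{lemma}\label{lem_slice}
If $v\in C_c^\infty$ is supported within distance $1/(2\Lambda)$ of $U$ and $0<r\leq1/\Lambda$, then
$$
r^\beta\|\nabla v\|\lesssim\|Zv\|+r^{1+\gamma}\|Z\nabla v\|+r^{1+2\gamma}\|\nabla^2v\|.
$$
\end{lemma}

\begin{proof}
Let $\dist(p,U)\leq1/\Lambda$, $\theta=a(p)$ and $t\in I_r$. We restrict all functions to the slice $y\mapsto p+S_\theta(y,t)$, $y\in J_r$, and denote by $|\cdot|_2$ the $L^2$-norm for the normalised measure on $J_r$. On the slice, $b=a-\theta$ satisfies $|b|\lesssim r^\gamma$.

Let $\eta\in\mathbb C^m$ be the mean of $\nabla_tv$ on the slice, and let $g=\nabla_tv-\eta$. Then
$$
Zv=(\nabla_yv+b\eta)+bg .
$$
Applying roughness to the real and imaginary parts gives $|\nabla_yv+b\eta|_2\geq r^\beta|\eta|/\Lambda$. By the Poincar\'e inequality on $J_r$,
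$$
|g|_2\leq Cr|\nabla_y\nabla_tv|_2\lesssim r|Z\nabla_tv|_2+r^{1+\gamma}|\nabla_t^2v|_2 .
$$
As $r^\beta\leq r^\gamma$, we obtain
$$
r^\beta|\nabla_tv|_2\lesssim|Zv|_2+r^\gamma|g|_2\lesssim|Zv|_2+r^{1+\gamma}|Z\nabla_tv|_2+r^{1+2\gamma}|\nabla^2_tv|_2 .
$$
We square this and integrate, first in $t\in I_r$ and then in $p$. The box $p+S_{a(p)}(J_r\times I_r)$ contains $p+B_{cr/\Lambda}$ and is contained in $p+B_{C\Lambda r}$. This gives the stated bound for $\nabla_tv$. The bound for $\nabla_xv=Zv-a\nabla_tv$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sub}]
Fix $\vartheta'\in(1-\gamma,\vartheta)$ and set $M=\|Zu\|+\|u\|_{H^{\vartheta'}}$. Let $0<\delta\leq1/\Lambda$. Lemma \ref{lem_comm}, with $\varphi=\rho$ and $\varphi=\partial_i\rho$, gives
$$
\|Zu_\delta\|+\delta\|Z\nabla u_\delta\|\lesssim M .
$$
For $0<\kappa\leq1/\Lambda$, define $r$ by $r^{1+2\gamma-\beta}=\kappa\delta$. Then $r\leq1/\Lambda$, $r^{1+\gamma}\leq\delta$ and $r^\beta=(\kappa\delta)^{1-\vartheta}$. We apply Lemma \ref{lem_slice} to $u_\delta$ and use \eqref{eq_besov2}:
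$$
\delta^{1-\vartheta}\|\nabla u_\delta\|\lesssim\kappa^{\vartheta-1}M+\kappa\|u\|_\vartheta .
$$
For $1/\Lambda\leq\delta\leq1$, the left-hand side is $\lesssim\|u\|$. The first inequality in \eqref{eq_besov1} now yields $\|u\|_\vartheta\lesssim\kappa^{\vartheta-1}M+\kappa\|u\|_\vartheta$. We absorb the last term by taking $\kappa=c\Lambda^{-k}$ with $c$ small and $k$ large. Thus $\|u\|_\vartheta\lesssim\|Zu\|+\|u\|_{H^{\vartheta'}}$. The second inequality in \eqref{eq_besov1} and Young's inequality conclude the proof.
\end{proof}

\section{Weyl laws}\label{sec_weyl}

\subsection{The hypotheses}

\begin{setting}\label{set}
The pair $(\gamma,\beta)$ is admissible, $\gamma\leq H\leq\beta$, and $Q=d+m(1+H)$. The map $a$ belongs to $C^{0,\gamma}(\bR^n)$. The set $\Omega$ is bounded and open with $|\partial\Omega|=0$, and $\Omega'$ is a bounded open neighbourhood of $\overline\Omega$. The positive definite matrix $A$ and the real function $V$ are continuous on $\bR^n$.
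\end{setting}

The blow-up of $a$ at the point $p$ and the scale $\ell$ is
$$
W_{p,\ell}(z)=\ell^{-H}\big(a(p+\ell z)-a(p)\big).
$$
We view it as an element of $\mathcal C=C(\bR^n,\bR^{d\times m})$, with the topology of locally uniform convergence. Its size and its roughness are controlled by
$$
\Xi_R(p,\ell)=1+\|W_{p,\ell}\|_{C^{0,\gamma}(B_R)}+\sup_{|z|\leq R,\ 0<r\leq1}\frac{\ell^Hr^\beta}{\Theta_a^*(p+\ell z,\ell r)} .
$$
In both hypotheses below, $\ell$ tends to $0$ along the sequence $1/N$, $N\in\mathbb N$.

\begin{hypothesis}\label{hyp1}
For all $R,k\geq 1$, we have $\limsup\int_{\Omega'}\Xi_R(p,\ell)^k\,dp<\infty$.
\end{hypothesis}

\begin{hypothesis}\label{hyp2}
The image of the Lebesgue measure of $\Omega'$ under $p\mapsto(p,W_{p,\ell})$ converges weakly to a measure $dp\,\bP_p(dW)$ on $\Omega'\times\mathcal C$. For almost every $p$, the probability $\bP_p$ is invariant under the maps
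$$
W\mapsto W(z+\cdot)-W(z),\quad z\in\bR^n,\qquad\mbox{and}\qquad W\mapsto\lambda^{-H}W(\lambda\,\cdot),\quad\lambda>0.
$$
\end{hypothesis}

Under Hypothesis \ref{hyp1}, for one small $\ell$, finitely many balls $p+B_\ell$ with $\Xi_1(p,\ell)<\infty$ cover $\overline\Omega$. Hence $a$ is $\beta$-rough near $\Omega$, and Corollary \ref{cor_close} defines $\cL_A$ on $L^2(\Omega)$.

\subsection{The model operators}
Given $p$ and $W\in\mathcal C$, and for $t,\tau\in\bR^m$, let $P^R_{t,\tau}$ be the magnetic Laplacian on $L^2(J_R)$ with form
$$
\int_{J_R}\Big|A(p)^{1/2}\Big(\nabla+iW\big(S_{a(p)}(y,t)\big)\tau\Big)\phi(y)\Big|^2dy,\qquad\phi\in H^1_0(J_R).
$$
This is our operator-valued symbol. Denoting by $\bE_p$ the expectation for $\bP_p$, we set
\begin{equation}\label{eq_c}
c_R(p,s)=\frac1{(2\pi)^mR^d}\int_{\bR^m}\bE_p\,\tr1_{(-\infty,s)}(P^R_{0,\tau})\,d\tau,\qquad c(p)=\sup_{R>0}c_R(p,1).
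\end{equation}

\begin{lemma}\label{lem_c}
Replacing $P^R_{0,\tau}$ by $P^R_{t,\tau}$ does not change $c_R(p,s)$. Moreover, $c(p)\in(0,\infty]$, and for $s>0$,
$$
c_R(p,s)\leq c(p)s^{Q/2}=\lim_{R\to\infty}c_R(p,s).
$$
\end{lemma}

\begin{proof}
A constant vector potential is removed by a gauge transformation. By the first invariance in Hypothesis \ref{hyp2}, the law of the spectrum therefore does not change when we change $t$ or translate the cube. Packing disjoint cubes gives
$$
c_{R'}(p,1)\geq(\lfloor R'/R\rfloor R/R')^d\,c_R(p,1),
$$
so $c_R(p,1)\to c(p)$. By the second invariance, the substitutions $y=s^{-1/2}y'$ and $\tau=s^{(1+H)/2}\tau'$ give $c_R(p,s)=s^{Q/2}c_{R\sqrt s}(p,1)$. Finally, if $R$ is large, then for each $W$ the operator $P^R_{0,\tau}$ has an eigenvalue below $1$ for all small $\tau$. Hence $c(p)>0$.
\end{proof}

\subsection{Results}

\begin{theorem}\label{thm_weyl}
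In Setting \ref{set} and under Hypotheses \ref{hyp1} and \ref{hyp2}, the function $c$ is integrable on $\Omega$, and for every $E\in\bR$,
$$
\lim_{\eps\to0}\eps^Q\,\tr1_{(-\infty,E]}(\eps^2\cL_A+V)=\int_\Omega c(p)\,(E-V(p))_+^{Q/2}\,dp .
$$
\end{theorem}

We first compare this with the formula of \cite{FM}.

\begin{corollary}\label{cor_lip}
Let $\Omega$, $A$, $V$ be as in Setting \ref{set}. Let $a$ be bounded, Lipschitz and $1$-rough near $\Omega$; for instance, let $Z$ be of class $C^1$ and of step two on $\overline\Omega$. Then
$$
\lim_{\eps\to0}\eps^{d+2m}\,\tr1_{(-\infty,E]}(\eps^2\cL_A+V)=\int_\Omega\int_{\widehat G_p}\tr1_{(-\infty,E]}\big(\pi(\cL_p)+V(p)\big)\,d\mu_p(\pi)\,dp .
$$
Here, for almost every $p$, $G_p$ is the step-two group with structure constants $[Z_i,Z_j](p)$, $\mu_p$ is its Plancherel measure, and $\cL_p$ is its invariant sub-Laplacian with matrix $A(p)$.
\end{corollary}

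\begin{proof}
Take $\gamma=H=\beta=1$ and $\Omega'$ close to $\Omega$. Then $\Xi_R$ is bounded for small $\ell$. By Rademacher's theorem, Hypothesis \ref{hyp2} holds with $\bP_p$ the Dirac mass at the linear map $Da(p)$.

The operator $P^R_{0,\tau}$ is the Dirichlet restriction of the partial Fourier transform of $\cL_p$ in the central variable, and its magnetic field is constant. Let $\nu_\tau(s)$ be the value on the diagonal of the spectral function of this Fourier transform. The normalised counting function of $P^R_{0,\tau}$ is at most $\nu_\tau(s)$, and converges to it at points of continuity \cite{CdV}. By homogeneity, $s=1$ is such a point for almost every $\tau$. Thus $c(p)=(2\pi)^{-m}\int\nu_\tau(1)\,d\tau$. This is the value at the identity of the convolution kernel of $1_{[0,1]}(\cL_p)$. We conclude by Fourier inversion on $G_p$ and homogeneity.
\end{proof}

\subsection{Asymptotics on small boxes}
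Set
$$
\ff(u)=E\|u\|^2-\ell^2\fq(u)-\int V|u|^2 .
$$
A finite family $(u_j)$ is \emph{suborthonormal} when $\sum_j|\langle u_j,\phi\rangle|^2\leq\|\phi\|^2$ for all $\phi$. For a bounded open set $U$, let $\cR_\ell(U,E)$ be the supremum of $\sum_j\ff(u_j)$ over such families in $C_c^\infty(U)$. By diagonalising $\ff$ on their span, we may restrict to orthonormal families with $\ff(u_j)>0$. The variational principle gives
$$
\cR_\ell(\Omega,E)=\tr(E-\ell^2\cL_A-V)_+ .
$$

Fix $K\geq1$ such that $S_\theta^{\pm1}(J_R\times I_L)\subset J_R\times I_{L+KR}$ for all $R,L>0$ and all values $\theta$ of $a$. For $R>K$, $p\in\Omega'$ and $0<\ell\leq1$, we set
$$
h=\ell^H,\qquad\cB(p)=p+\ell(J_R\times I_{R^2}),
$$
and
$$
\cE(p,W,L)=\frac1{(2\pi)^m}\int_{I_L}\int_{\bR^m}\tr\big(E-V(p)-P^R_{t,\tau}\big)_+\,d\tau\,dt .
$$

\begin{lemma}\label{lem_local}
Fix $R>K$ and $E$. There exist $R'$, $C$ and $k$ with the following properties.
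\begin{enumerate}
\item We have $h^m\cR_\ell(\cB(p),E)\leq C\,\Xi_{R'}(p,\ell)^k$.
\item Suppose that $\ell_i\to0$, $p_i\to p$, $W_{p_i,\ell_i}\to W$ in $\mathcal C$, and that $\Xi_{R'}(p_i,\ell_i)$ is bounded. Then every limit point of $h_i^m\cR_{\ell_i}(\cB(p_i),E)$ lies between $\cE(p,W,R^2-KR)$ and $\cE(p,W,R^2+2KR)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Rescaling.} Write $\theta=a(p)$ and use the coordinates $(y,s)\mapsto p+\ell S_\theta(y,hs)$, normalising the $L^2$-norm accordingly. Then
$$
\ell Z=Z_b:=\nabla_y+b\nabla_s,\qquad b(y,s)=W_{p,\ell}\big(S_\theta(y,hs)\big),
$$
and $\cB(p)$ becomes a set $U$ with
$$
J_R\times h^{-1}I_{R^2-KR}\subset U\subset J_R\times h^{-1}I_{R^2+KR}.
$$
Let $p'$ be a point within distance $1$ of $U$, and let $q$ be the corresponding point in the original coordinates. As $\theta+hb(p')=a(q)$ and $h\leq1$, each slice in the definition of $\Theta^*_b(p',r)$ corresponds to a slice in the definition of $\Theta_a^*(q,\ell r)$. Hence
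$$
\Theta^*_b(p',r)\geq h^{-1}\Theta^*_a(q,\ell r),\qquad 0<r\leq1 .
$$
All these slices lie in $p+\ell B_{R'/2}$, for some $R'$ depending only on $R$ and $\sup|a|$. In the definition of $b$, we multiply $W_{p,\ell}$ by a fixed function in $C_c^\infty(B_{R'})$ equal to $1$ on $B_{R'/2}$. With $\Xi=\Xi_{R'}(p,\ell)$, Theorem \ref{thm_sub} then applies to $b$ and $U$, with $\Lambda=C\Xi$. Moreover,
\begin{equation}\label{eq_slow}
[b(y,\cdot)]_\gamma\leq C\Xi h^\gamma .
\end{equation}

\emph{Part (1).} Let $u_1,\dots,u_M\in C_c^\infty(U)$ be orthonormal with $\ff(u_j)>0$. Then $\|Z_bu_j\|\leq C$, so $\|u_j\|_\vartheta\leq C\Xi^k$. By \eqref{eq_besov2}, $\|\rho_\delta*u_j\|\geq1/2$ for $\delta=c\,\Xi^{-k/\vartheta}$. Comparing with the Hilbert--Schmidt norm of $u\mapsto\rho_\delta*u$ on $L^2(U)$, we get
\begin{equation}\label{eq_M}
M\leq4|U|\,\|\rho_\delta\|^2\leq Ch^{-m}\,\Xi^{kn/\vartheta}.
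\end{equation}
Since $\ff(u_j)\leq C$, Part (1) follows.

\emph{Coherent states.} We turn to Part (2) and omit the index $i$; from now on, $p$ denotes the limit point. Set $w=W\circ S_{a(p)}$. Within distance $1$ of $U$, we have $b(y,s)-w(y,t)\to0$ uniformly for $|hs-t|\leq h^{1/2}$. On the boxes, $A$ and $V$ converge uniformly to $A(p)$ and $V(p)$.

Fix $g\in C_c^\infty(\bR^m)$ supported in the unit ball with $\|g\|=1$, and set
$$
g_{t,\tau}(s)=h^{m/4}g\big(h^{-1/2}(hs-t)\big)e^{i\tau\cdot s},\qquad d\omega=(2\pi h)^{-m}\,dt\,d\tau .
$$
Then $\int|g_{t,\tau}\rangle\langle g_{t,\tau}|\,d\omega$ is the identity of $L^2(\bR^m)$. Also $\nabla_sg_{t,\tau}=i\tau g_{t,\tau}+h^{1/2}g'_{t,\tau}$, where $g'_{t,\tau}$ is defined in the same way from $\nabla g$.

\emph{Lower bound.} Let $L<R^2-KR$ and $T<\infty$. For $t\in I_L$, $|\tau|\leq T$ and $\phi\in H_0^1(J_R)$, the function $\phi\otimes g_{t,\tau}$ belongs to $H^1_0(U)$ when $h$ is small. Uniformly in these parameters,
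$$
\big\|Z_b(\phi\otimes g_{t,\tau})-\big((\nabla+iw(\cdot,t)\tau)\phi\big)\otimes g_{t,\tau}\big\|=o(1)\|\phi\|.
$$
The operator
$$
\Gamma=\int_{t\in I_L,\ |\tau|\leq T}1_{(-\infty,E-V(p))}(P^R_{t,\tau})\otimes|g_{t,\tau}\rangle\langle g_{t,\tau}|\,d\omega
$$
satisfies $0\leq\Gamma\leq1$, and the projections in the integrand have bounded rank. Testing the variational principle with $\Gamma$ gives
$$
h^m\cR_\ell\geq\frac1{(2\pi)^m}\int_{I_L}\int_{|\tau|\leq T}\tr\big(E-V(p)-P^R_{t,\tau}\big)_+\,d\tau\,dt-o(1).
$$
We then let $T\to\infty$ and $L\to R^2-KR$.

\emph{Upper bound.} Let $(u_j)$ be as in Part (1). Now $M\leq Ch^{-m}$ and $\|u_j\|_\vartheta\leq C$. Fix $\delta\in(0,1)$, and let $v_j$ be the mollification of $u_j$ at scale $\delta$ in the variable $s$ only. The family $(v_j)$ is suborthonormal, and
$$
\|v_j-u_j\|\leq C\delta^\vartheta,\qquad\|\nabla_sv_j\|\leq C/\delta .
$$
We apply Lemma \ref{lem_comm} in the variable $s$, for each $y$. By \eqref{eq_slow},
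$$
\|A(p)^{1/2}Z_bv_j\|\leq\|A(p)^{1/2}Z_bu_j\|+Ch^\gamma .
$$
Let $\phi_j^{t,\tau}=\int v_j(\cdot,s)\overline{g_{t,\tau}(s)}\,ds\in C_c^\infty(J_R)$. For small $h$, this vanishes unless $t\in I_{R^2+2KR}$. An integration by parts gives
$$
(\nabla+iw(\cdot,t)\tau)\phi_j^{t,\tau}=\int(Z_bv_j)\overline{g_{t,\tau}}\,ds+\int\big(w(\cdot,t)-b\big)\nabla_sv_j\,\overline{g_{t,\tau}}\,ds+h^{1/2}w(\cdot,t)\int v_j\overline{g'_{t,\tau}}\,ds .
$$
By the Plancherel formula in $\tau$, the last two terms have norms $o(1)/\delta$ and $O(h^{1/2})$ in $L^2(dy\,d\omega)$. Consequently, in the sense of forms and uniformly in $j$,
$$
\ff(u_j)\leq\int\big\langle\big(E-V(p)-P^R_{t,\tau}\big)\phi_j^{t,\tau},\phi_j^{t,\tau}\big\rangle\,d\omega+C\delta^\vartheta+o(1).
$$
For each $(t,\tau)$, the family $(\phi_j^{t,\tau})_j$ is suborthonormal in $L^2(J_R)$. Summing over $j$ therefore yields
$$
h^m\cR_\ell\leq\cE(p,W,R^2+2KR)+C\delta^\vartheta+o(1).
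$$
We let $h\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_weyl}}
We first compare $\Omega$ with the boxes. Tile $\bR^n$ by translates of $\cB(0)$, keep those contained in $\Omega$, and average over the translations of the tiling. This gives
\begin{equation}\label{eq_low}
\ell^nR^{d+2m}\,\cR_\ell(\Omega,E)\geq\int_{\{p:\ \cB(p)\subset\Omega\}}\cR_\ell(\cB(p),E)\,dp .
\end{equation}

For the other direction, choose $\chi\in C_c^\infty(J_R\times I_{R^2})$ with
$$
0\leq\chi\leq1,\qquad|\nabla\chi|\leq CR^{-1/2},\qquad\|\chi\|^2\geq(1-CR^{-1/2})R^{d+2m},
$$
and set $\chi_p=\chi((\cdot-p)/\ell)$. Since $\int\chi_p^2\,dp$ is constant, $\int\chi_pZ\chi_p\,dp=0$. As $a$ is bounded, we obtain
$$
\int\ell^2\fq(\chi_pu)\,dp\leq\ell^n\|\chi\|^2\big(\ell^2\fq(u)+C_0R^{-1}\|u\|^2\big),
$$
with $C_0$ independent of $R$. Multiplication by $\chi_p$ preserves suborthonormality. Hence
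\begin{equation}\label{eq_up}
\ell^n\|\chi\|^2\,\cR_\ell(\Omega,E)\leq\int_{\{p:\ \cB(p)\cap\Omega\neq\emptyset\}}\cR_\ell(\cB(p),E+C_0/R)\,dp .
\end{equation}

We now fix $R$ and let $\ell=1/N\to0$, noting that $\ell^nh^m=\ell^Q$. Take $p$ uniformly distributed in $\Omega'$. By our hypotheses, every subsequence has a further subsequence along which $(p,W_{p,\ell},\Xi_{R'}(p,\ell))$ converges in law. By Skorokhod's theorem, we may realise this convergence almost surely. Lemma \ref{lem_local} (1) and Hypothesis \ref{hyp1} show that $h^m\cR_\ell(\cB(p),E)$ is bounded in $L^2$, hence uniformly integrable. We may therefore apply Fatou's lemma in both directions, together with Lemma \ref{lem_local} (2). By Lemma \ref{lem_c},
$$
\bE_p\,\cE(p,W,L)=L^mR^d\int_0^{(E-V(p))_+}c_R(p,s)\,ds .
$$
Set
$$
F(E)=\frac1{1+Q/2}\int_\Omega c(p)(E-V(p))_+^{1+Q/2}\,dp .
$$
As $|\partial\Omega|=0$, the inequalities \eqref{eq_low} and \eqref{eq_up} give
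\begin{align*}
\liminf\ell^Q\cR_\ell(\Omega,E)&\geq(1-K/R)^m\int_\Omega\int_0^{(E-V(p))_+}c_R(p,s)\,ds\,dp,\\
\limsup\ell^Q\cR_\ell(\Omega,E)&\leq(1+CR^{-1/2})\,F(E+C_0/R).
\end{align*}
Letting $R\to\infty$ in the first line, we get $\liminf\ell^Q\cR_\ell(\Omega,E)\geq F(E)$ by Lemma \ref{lem_c} and Fatou's lemma. The left-hand side is finite, by \eqref{eq_up}, Lemma \ref{lem_local} (1) and Hypothesis \ref{hyp1}. Taking $E$ large shows that $c\in L^1(\Omega)$, so $F$ is of class $C^1$. The second line now gives $\ell^Q\cR_\ell(\Omega,E)\to F(E)$.

Since $\cR_\ell(\Omega,E)$ is monotone in $\ell$, the convergence extends from $\ell=1/N$ to all $\ell=\eps\to0$. The function $E\mapsto\cR_\eps(\Omega,E)$ is convex, and its right derivative is $\tr1_{(-\infty,E]}(\eps^2\cL_A+V)$. When convex functions converge to a differentiable function, their right derivatives converge to its derivative. This proves the theorem. \qed

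\section{Fractional Brownian perturbations}\label{sec_fbm}

\subsection{Decomposition into scales}
Fix $H\in(0,1)$ and a non-zero real radial function $\psi\in C_c^\infty(B_1)$. Let $\xi$ be a $d\times m$ matrix of independent white noises on $\bR^n\times(0,\infty)$, with intensity $r^{-n-1}dz'dr$. For $0<T\leq\infty$, set
$$
\sW^T(z)=\int_{0<r<T}r^H\Big(\psi\Big(\frac{z-z'}r\Big)-\psi\Big(\frac{-z'}r\Big)\Big)\,\xi(dz',dr).
$$
By scaling and rotation invariance, we can normalise $\psi$ so that each entry of $\sW^\infty(z)-\sW^\infty(z')$ has variance $|z-z'|^{2H}$. We may thus take $\sW=\sW^\infty$. The following properties are read off from the definition.
\begin{itemize}
\item The field $\sW^T$ has stationary increments, and $\ell^{-H}\sW^T(\ell\,\cdot)$ has the law of $\sW^{T/\ell}$.
\item The increments of $\sW^T$ within two sets at distance at least $2T$ are independent.
\item For $\gamma<H$, all the moments of $\|\sW^T\|_{C^{0,\gamma}(B_R)}$ are bounded uniformly in $T$, by Kolmogorov's criterion.
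\item The field $\sW-\sW^T$ is smooth and independent of $\sW^T$. Its derivatives of order $k\geq1$ are stationary, with variance $O(T^{2H-2k})$.
\end{itemize}

\subsection{Roughness estimates}
Let $0<\gamma<H<\beta\leq1$. For $W\in\mathcal C$ and $R\geq1$, set $R_*=2n(R+1)$ and
$$
Y_R(W)=1+\|W\|_{C^{0,\gamma}(B_{R_*})}+\sup\Big\{\frac{r^\beta}{\Theta_W(z,\theta,r)}:\ |z|\leq R,\ |\theta|\leq R,\ 0<r\leq1\Big\}.
$$
This depends only on the restriction of $W$ to $B_{R_*}$. It is uniform in the slope $\theta$, which allows us later to insert a slope that depends on the noise.

\begin{lemma}\label{lem_moments}
Let $f\in C^{0,\gamma}_{loc}(\bR^n,\bR^{d\times m})$ be deterministic and let $\sigma\neq0$. For all $R,k\geq1$,
$$
\sup_{1\leq T\leq\infty}\bE\,Y_R(f+\sigma\sW^T)^k<\infty .
$$
\end{lemma}

\begin{proof}
Write $W=f+\sigma\sW^T$, and let $D(z,\theta,\eta,r)$ be the infimum over gradients in \eqref{eq_Theta} for $W$ and a fixed unit vector $\eta$. Let $M\in\mathbb N$. As $d\geq2$, there exist orthonormal divergence-free fields $w_1,\dots,w_M\in C_c^\infty(J_1,\bR^d)$. They are orthogonal to all gradients, and in particular to constants. By Bessel's inequality, the Gaussian vector with components
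$$
G_i=r^{-H}\int_{J_1}w_i(y)\cdot W\big(z+rS_\theta(y,0)\big)\eta\,dy
$$
satisfies $|G|\leq r^{-H}D(z,\theta,\eta,r)$.

Since $r\leq T$, the covariance of $G$ is at least the covariance contributed by $\sigma\sW^r$. By scaling and stationarity, the latter is the quadratic form
$$
w\mapsto\sigma^2\int_{\bR^n}|\widehat w(\zeta_x+\theta\zeta_t)|^2\,\Sigma(\zeta)\,d\zeta,\qquad\Sigma(\zeta)=C\int_0^1s^{2H+n-1}|\widehat\psi(s\zeta)|^2\,ds,
$$
on the span of the $w_i$. The function $\Sigma$ is integrable, and it is positive almost everywhere because $\widehat\psi$ is analytic. The form is therefore positive definite and continuous in $\theta$. So the density of $G$ is bounded uniformly in all the parameters, and
\begin{equation}\label{eq_ball}
\bP\big(D(z,\theta,\eta,r)\leq2\delta r^\beta\big)\leq C_M(\delta r^{\beta-H})^M,\qquad0<\delta<1.
\end{equation}

Outside an event of probability $O(\delta^k)$ for every $k$, we have $\|W\|_{C^{0,\gamma}(B_{R_*})}\leq1/\delta$. Then $D$ is $\gamma$-H\"older in $(z,\theta,\eta)$ with constant $C/\delta$. If in addition $\Theta_W(z,\theta,r)\leq\delta r^\beta$ for some $(z,\theta)$, then $D\leq2\delta r^\beta$ at some point of a deterministic net of cardinality $C(\delta r)^{-k_0}$. Here $k_0$ does not depend on $M$.

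It suffices to consider dyadic $r$, because $\Theta_W(z,\theta,r)\geq2^{-d/2}\Theta_W(z,\theta,r')$ for $r/2\leq r'\leq r$. We sum \eqref{eq_ball} over the nets and over dyadic $r\leq1$. For $M$ large, this gives $\bP(Y_R(W)>C/\delta)=O(\delta^{M-k_0})$. As $M$ is arbitrary, the lemma follows.
\end{proof}

The next statement uses prevalence, the notion of `almost every' from \cite{HSY}.

\begin{corollary}\label{cor_prev}
Let $0<\gamma<1$ and let $U$ be bounded and open. For a prevalent set of $a\in C^{0,\gamma}(\bR^n,\bR^{d\times m})$, the subelliptic estimate holds on $U$ for every $\vartheta<1/(1+\gamma)$, and so does the conclusion of Corollary \ref{cor_close}.
\end{corollary}

\begin{proof}
Let $(\gamma,\beta)$ be admissible with $\beta>\gamma$, and choose $H\in(\gamma,\beta)$. Let $\chi\in C_c^\infty$ be equal to $1$ near $\overline U$. The law of $\chi\sW$ is tight in $C^{0,\gamma}$. By Lemma \ref{lem_moments}, for every $f\in C^{0,\gamma}$, the map $f+\chi\sW$ is almost surely $\beta$-rough near $U$. The Borel set of maps that are $\beta$-rough near $U$ is thus prevalent. We intersect these sets along a sequence $\beta\to\gamma$ and apply Theorem \ref{thm_sub}.
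\end{proof}

\subsection{Proof of Theorem \ref{thm_intro}}
It suffices to treat the sets $\Omega$ whose closure lies in a given ball $\Omega'$ of integer radius. We multiply $a$ by a cut-off function equal to $1$ on a larger ball; this affects none of the quantities below for small $\ell$.

Part (1) follows from Lemma \ref{lem_moments} and Theorem \ref{thm_sub}, applied along a sequence of admissible pairs tending to $(H,H)$, and from Remark \ref{rem_opt}.

For Part (2), fix an admissible pair with $\gamma<H<\beta\leq1$. We show that Hypotheses \ref{hyp1} and \ref{hyp2} hold almost surely, with $\bP_p$ the law of $\sigma\sW$. Let $\ell=1/N$ and $T=\ell^{1/2}$, and set
$$
W'_{p,\ell}(z)=\sigma\ell^{-H}\big(\sW^T(p+\ell z)-\sW^T(p)\big).
$$
This field has the law of $\sigma\sW^{1/T}$. Below, $R$ ranges over the integers.

\emph{The large scales are negligible.} We use the Sobolev inequality on balls of radius $T$, Gaussian moment bounds and the Borel--Cantelli lemma. They show that for each $\delta>0$, almost surely, $|\nabla(\sW-\sW^T)|\leq T^{H-1}\ell^{-\delta}$ on any given compact set for large $N$. Recall that $a_0$ is locally Lipschitz, and set $\kappa=(1-H)/3$. Then, almost surely, for large $N$ and all $p\in\Omega'$,
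\begin{equation}\label{eq_large}
W_{p,\ell}-W'_{p,\ell}\ \mbox{ vanishes at $0$ and is $\ell^\kappa$-Lipschitz on $B_{R_*}$.}
\end{equation}

Next, $Y_R(W'_{p,\ell})\leq CY_{R+n}(W'_{p',\ell})$ whenever $|p-p'|\leq n\ell$. We apply Lemma \ref{lem_moments} and Markov's inequality at the $O(N^n)$ points $p'\in\ell\mathbb Z^n$ near $\Omega'$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eq_sup}
\sup_{p\in\Omega'}Y_R(W'_{p,\ell})\leq\ell^{-\kappa/2}\qquad\mbox{for large }N .
\end{equation}
By \eqref{eq_large}, replacing $W'_{p,\ell}$ by $W_{p,\ell}$ changes $\Theta(z,\theta,r)$ by at most $C\ell^\kappa r\leq C\ell^\kappa r^\beta$. With \eqref{eq_sup}, this gives $Y_R(W_{p,\ell})\leq CY_R(W'_{p,\ell})$ for large $N$. We also have
$$
\Theta_a^*(p+\ell z,\ell r)=\ell^H\inf_{t\in I_r}\Theta_{W_{p,\ell}}\big(z+(0,t),a(p+\ell z),r\big).
$$
Therefore, for large $N$ and all $p\in\Omega'$,
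\begin{equation}\label{eq_XiY}
\Xi_{R_0}(p,\ell)\leq CY_R(W'_{p,\ell})\qquad\mbox{provided that }R\geq R_0+n+\sup|a| .
\end{equation}

\emph{A law of large numbers.} Let $f$ be bounded and continuous on $\Omega'$. Let $\Phi$ be either $Y_R^k$ or a bounded Lipschitz function of the restriction of $W$ to $B_{R_*}$. The variables $\Phi(W'_{p,\ell})$ have bounded second moments, by Lemma \ref{lem_moments}. For large $N$, they are independent at points $p$ more than $3T$ apart. Hence
$$
{\rm Var}\int_{\Omega'}f(p)\Phi(W'_{p,\ell})\,dp=O(T^n)=O(N^{-n/2}).
$$
This is summable in $N$, since $n\geq3$. So, almost surely,
$$
\int_{\Omega'}f(p)\Phi(W'_{p,\ell})\,dp-\bE\,\Phi(\sigma\sW^{1/T})\int_{\Omega'}f(p)\,dp\longrightarrow0 .
$$
For $f=1$ and $\Phi=Y_R^k$, this gives Hypothesis \ref{hyp1}, by \eqref{eq_XiY} and Lemma \ref{lem_moments}. For bounded Lipschitz $\Phi$, we have $\bE\,\Phi(\sigma\sW^{1/T})\to\bE\,\Phi(\sigma\sW)$, and \eqref{eq_large} allows us to replace $W'_{p,\ell}$ by $W_{p,\ell}$. Countably many pairs $(f,\Phi)$ determine weak convergence, so Hypothesis \ref{hyp2} holds.

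Neither hypothesis involves $A$ or $V$. On one event of probability one, Corollary \ref{cor_close} and Theorem \ref{thm_weyl} thus apply to all $\Omega$, $A$ and $V$. Let $\mathbf c(\theta,A)$ be defined by \eqref{eq_c} for the law of $\sW$, with $\theta$ and $A$ in place of $a(p)$ and $A(p)$. The change of variable $\tau\mapsto\tau/\sigma$ gives $c(p)=|\sigma|^{-m}\mathbf c(a(p),A(p))$, which completes the proof. \qed

\appendix

\section{Proof of Lemma \ref{lem_comm}}\label{app}

The value of the commutator at $p$ is
$$
\int k_p(z)\,\partial_iu(p-z)\,dz,\qquad k_p(z)=\big(b(p)-b(p-z)\big)\varphi_\delta(z).
$$
The kernel $k_p$ is supported in $\{|z|\leq C\delta\}$. Uniformly in $p$, it satisfies
$$
|k_p|\leq C[b]_\gamma\delta^{\gamma-N},\qquad[k_p]_\gamma\leq C[b]_\gamma\delta^{-N}.
$$
Let $u=\sum_{j\geq0}u^{(j)}$ be a Littlewood--Paley decomposition. If $2^j\delta\leq1$, Young's inequality bounds the contribution of $u^{(j)}$ by
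$$
C[b]_\gamma\delta^\gamma2^j\|u^{(j)}\|\leq C[b]_\gamma2^{j(1-\gamma)}\|u^{(j)}\|.
$$
If $2^j\delta>1$, we mollify $k_p$ at scale $2^{-j}$. This gives $k_p=k_p'+k_p''$, with both terms supported in $\{|z|\leq C\delta\}$ and
$$
|k'_p|\leq C[b]_\gamma2^{-j\gamma}\delta^{-N},\qquad|\nabla k_p''|\leq C[b]_\gamma2^{j(1-\gamma)}\delta^{-N}.
$$
We integrate by parts in the term containing $k''_p$. Young's inequality again bounds the contribution of $u^{(j)}$ by $C[b]_\gamma2^{j(1-\gamma)}\|u^{(j)}\|$. Finally, $\sum_j2^{j(1-\gamma)}\|u^{(j)}\|\leq C\|u\|_{H^{\vartheta'}}$, because $\vartheta'>1-\gamma$. \qed

\begin{thebibliography}{LMSZ}

\bibitem[BBP]{BBP} M. Bramanti, L. Brandolini and M. Pedroni, \emph{Basic properties of nonsmooth H\"ormander's vector fields and Poincar\'e's inequality}, Forum Math. 25 (2013).

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{L'asymptotique de Weyl pour les bouteilles magn\'etiques}, Comm. Math. Phys. 105 (1986).

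\bibitem[CHT]{CHT} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.

\bibitem[CCW]{CCW} M. Colombo, M. Coti Zelati and K. Widmayer, \emph{Mixing and diffusion for rough shear flows}, Ars Inven. Anal. (2021).

\bibitem[FM]{FM} V. Fischer and S. Mikkelsen, \emph{Semiclassical functional calculus on nilpotent Lie groups and their compact nilmanifolds}, arXiv preprint, September 2024.

\bibitem[FL]{FL} B. Franchi and E. Lanconelli, \emph{An embedding theorem for Sobolev spaces related to non-smooth vector fields and Harnack inequality}, Comm. Partial Differential Equations 9 (1984).

\bibitem[Fr]{Fr} R. L. Frank, \emph{Weyl's law under minimal assumptions}, arXiv:2202.00323.

\bibitem[GG]{GG} L. Galeati and M. Gubinelli, \emph{Mixing for generic rough shear flows}, SIAM J. Math. Anal. 55 (2023).

\bibitem[HP]{HP} M. Hairer and N. S. Pillai, \emph{Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths}, Ann. Probab. 41 (2013).

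\bibitem[Ho]{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[LMSZ]{LMSZ} S. Liu, E. McDonald, F. Sukochev and D. Zanin, \emph{Weyl asymptotic formulas in the nilpotent Lie group setting}, arXiv:2605.09306.

\bibitem[Me]{Me} G. M\'etivier, \emph{Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques}, Comm. Partial Differential Equations 1 (1976).

\bibitem[Mi]{Mi} S. Mikkelsen, \emph{Optimal semiclassical spectral asymptotics for differential operators with non-smooth coefficients}, arXiv:2209.06371.

\bibitem[MM]{MM} A. Montanari and D. Morbidelli, \emph{Nonsmooth H\"ormander vector fields and their control balls}, arXiv:0812.2369.

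\bibitem[MoM]{MoM} L. Morin and A. Mouzard, \emph{2D random magnetic Laplacian with white noise magnetic field}, arXiv:2101.05020.

\bibitem[RS]{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem[Si]{Si} S. N. Simi\'c, \emph{A lower bound on the subriemannian distance for H\"older distributions}, arXiv:0709.3864.

\bibitem[Ts]{Ts} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, arXiv:1601.00063.

\bibitem[Tu]{Tu} S. T\"ureli, \emph{The ball-box theorem for a class of non-differentiable tangent subbundles}, arXiv:1606.00628.

\bibitem[We]{We} D. Wei, \emph{Diffusion and mixing in fluid flow via the resolvent estimate}, Sci. China Math. 64 (2021).

\end{thebibliography}

\end{document}
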